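# Newman's conjecture for the partition function holds for every modulus coprime to 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** Newman conjectured in 1960 that the partition function $p(n)$ lies in every residue class modulo every $M$ infinitely often. We prove this for every $M$ coprime to $6$. Every class already occurs infinitely often among the values $p((23m^2+1)/24)$. The main tool is the Shimura lift for the eta multiplier of Ahlgren, Andersen and Dicks, whose level is squarefree at $2$ and $3$.

## 1. Introduction

**Conjecture (Newman [Ne]).** For all integers $M\ge1$ and $r$, there are infinitely many $n$ with $p(n)\equiv r\pmod M$.

### Previous results

Kolberg, Newman, Atkin and Kløve settled several small moduli; see [CL] for the history. Ono [On] treated the primes $5\le M<1000$. Ahlgren [Ah] treated $r=0$ for all $M$ coprime to $6$, and gave a criterion for the other classes. Building on work of Bruinier and Ono [BO], Ahlgren and Boylan proved the conjecture for all primes $\ell\ge5$ [AB1] and for all their powers [AB2].

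For moduli with several prime factors, the best result we know is due to Choi and Lee [CL]. For each fixed $d$, they prove the conjecture for a subset of relative density one among the integers with exactly $d$ prime divisors. The counting bound in [AB2, CL] for a nonzero class is $\gg\sqrt X/\log X$.

### New results

**Theorem 1.** *Let $M\geq 1$ be coprime to $6$, and let $r\in\mathbb Z$. There are infinitely many $m$ coprime to $6$ with*
$$p\Big(\frac{23m^2+1}{24}\Big)\equiv r\pmod M .$$
*Moreover, there is $\delta=\delta(M)>0$ such that, as $X\to\infty$,*
$$\#\{n\le X: p(n)\equiv r \pmod M\}\gg_M \frac{\sqrt X}{(\log X)^{1-\delta}} .$$

In particular, the values of $p$ are dense in $\prod_{\ell\ge5}\mathbb Z_\ell$. We prove nothing about moduli divisible by $2$ or $3$.

Theorem 1 does not follow from the prime power case. The sets of $n$ supplied by that case have density zero, and there is no evident reason for them to intersect.

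Modulo $\ell^e$, the series $\sum p(\frac{n+1}{24})q^{n/24}$ becomes a cusp form after restriction to the exponents with $(\frac{-n}\ell)\ne1$. We work in the single square class $n=23m^2$. If $\ell$ does not split in $\mathbb Q(\sqrt{-23})$, the whole class is available. If $\ell$ splits, we must take $\ell\mid m$, and this can kill the value modulo another prime factor of $M$. A suitable high power of $\ell$ is harmless modulo the other primes, so we need the following result.

**Theorem 2.** *Let $\ell\ge5$ be a prime that splits in $\mathbb Q(\sqrt{-23})$. For every $j\ge1$ there is an $m$ coprime to $6\ell$ with*
$$p\Big(\frac{23\,\ell^{2j}m^2+1}{24}\Big)\not\equiv0\pmod\ell .$$

### Method

The key idea of [AAD], which extends work of Yang [Ya], is that a form of level $N$ with the eta multiplier has a Shimura lift of level $6N$. The classical lift has level $288N$. We use this gain in two ways.

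- For Theorem 2 we work on $X_0(6)$. On this curve a supersingular point count leaves only $\ell=13$ to check, and the remaining obstruction lies in a three-dimensional space.
- For Theorem 1 we use that the Galois representations of the lifts are unipotent on inertia at $2$ and $3$. This makes the conditions modulo different primes independent.

The weight $4$ lift of §2 and a count of supersingular zeros also appear in Rolen's work [Ro] on the smallest parts function. Our use of the operator $\Theta$ follows [Jo, AB1]. The multipliers $2i+1$ in §5 come from [BO].

## 2. Shimura lifts

Put $e(x)=e^{2\pi ix}$ and $q=e(\tau)$. Let $\nu$ be the multiplier of Dedekind's $\eta$. We write $M^!_k(N,\nu^t)$ and $S_k(N,\nu^t)$ for the weakly holomorphic forms and the cusp forms of weight $k$ and multiplier $\nu^t$ on $\Gamma_0(N)$. Set
$$F=\frac1\eta=\sum a(n)q^{n/24},\qquad a(n)=p\Big(\frac{n+1}{24}\Big),$$
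$$\chi_{12}=\Big(\frac{12}\cdot\Big),\qquad \chi=\Big(\frac\cdot{23}\Big)=\Big(\frac{-23}\cdot\Big),\qquad A(m)=\chi_{12}(m)\,a(23m^2).$$
Thus $A(1)=1$, and $A(m)=0$ unless $(m,6)=1$. Note that $\chi(2)=\chi(3)=1$. We call a prime $\ell\ge5$ *split* if $\chi(\ell)=1$. The only split prime below $29$ is $13$.

Let $t$ be squarefree, positive and coprime to $6$. For $G=\sum c(n)q^{n/24}\in M^!_{\lambda+1/2}(N,\nu^t)$, define the formal series
$$\mathcal S_t(G)=\sum_{n\ge1}\ \sum_{\substack{d\mid n\\(d,N)=1}}\Big(\frac dt\Big)d^{\lambda-1}\chi_{12}(n/d)\,c(tn^2/d^2)\,q^n .$$

**Theorem A** ([AAD, Theorem 1.1], with trivial character). *Let $\lambda\ge2$, $(N,6)=1$ and $G\in S_{\lambda+1/2}(N,\nu^t)$. Then $\mathcal S_t(G)\in S_{2\lambda}(\Gamma_0(6N))$. For primes $Q\ge5$ we have $\mathcal S_t(T_{Q^2}G)=\chi_{12}(Q)\,T_Q\mathcal S_t(G)$.*

We also use the following fact ([ABR, §2], [AAT, §2.1]). For every prime $\ell\ge5$ there is a form with integer coefficients
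$$F^{(\ell)}\in S_{(\ell-2)/2}(1,\nu^{-\ell}),\qquad F^{(\ell)}\equiv\sum a(\ell n)q^{n/24}\pmod\ell. \tag{1}$$

### 2.1. Lifts of forms with a pole

Let $Z\subset X_0(6)$ be the set of points given by roots of integral binary quadratic forms $[6\alpha,\beta,\gamma]$ of discriminant $-23$. There are four possibilities for $\beta$ modulo $12$. Each gives $h(-23)=3$ points [GKZ, §I.1], so $|Z|=12$.

**Proposition 3.** *Let $\{s,t\}=\{1,23\}$ and $\lambda\ge2$. Suppose that $G\in M^!_{\lambda+1/2}(1,\nu^t)$ has principal part $q^{-s/24}$. Then $\mathcal S_t(G)$ is the expansion at $\infty$ of a meromorphic modular form of weight $2\lambda$ on $\Gamma_0(6)$. This form is holomorphic outside $Z$, including at the cusps, and its poles have order at most $\lambda$.*

We use the following case of Borcherds' theorem [Bo, Theorem 14.3]; see also [LZ].

**Theorem B.** *Let $L$ be an even lattice of signature $(2,1)$ with dual $L'$, and let $\lambda\ge2$. Let $\mathbf G=\sum_{x\in L'/L}\sum_n c_x(n)q^n\mathfrak e_x$ be a weakly holomorphic form of weight $\lambda+1/2$ for the Weil representation of $L$, with all $c_x(0)=0$. Then there is a meromorphic form $\Psi$ of weight $2\lambda$ on the upper half-plane with the following properties.*

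1. *It is modular for the elements of $\mathrm{SL}_2(\mathbb R)$ that preserve $L$ and $\mathbf G$.*
2. *Its only singularities are poles of order at most $\lambda$ at the points $x^\perp$, where $x\in L'$, $(x,x)<0$ and $c_x((x,x)/2)\neq0$.*
3. *At the cusp given by a primitive isotropic $z\in L$, its expansion is*
$$\sum_{d\ge1}\sum_x d^{\lambda-1}c_x\big((x,x)/2\big)\,e\big(d\,(x,Z_\tau)\big).$$
*Here $Z_\tau$ is the isotropic vector representing $\tau$ with $(Z_\tau,z)=1$, and $x$ runs over the classes in $(L'\cap z^\perp)/\mathbb Zz$ with $\operatorname{Im}(x,Z_\tau)>0$.*

*Proof of Proposition 3.* We twist by a genus character, as in [GKZ, AE]. On binary forms $x=[6\alpha,\beta,\gamma]=6\alpha X^2+\beta XY+\gamma Y^2$, put
$$(x,x')=\frac{\beta\beta'-12\alpha\gamma'-12\alpha'\gamma}{12t},\qquad\text{so that}\qquad \frac{(x,x)}2=\frac{\operatorname{disc}x}{24t}.$$
Let $L$ be given by $\alpha,\gamma\in t\mathbb Z$ and $\beta\in12t\mathbb Z$. It is even of signature $(2,1)$, and $L'$ is given by $\alpha,\beta,\gamma\in\mathbb Z$.

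If $t=1$, put $\kappa=1$. If $t=23$, put $\kappa(x)=\chi(u)$ when $x$ is congruent modulo $23$ to $u$ times the square of a nonzero linear form, and $\kappa(x)=0$ otherwise. Then $v(x)=\chi_{12}(\beta)\kappa(x)$ is a function on $L'/L$. The group $\Gamma_0(6)$ acts by substitution and preserves $L$, $\kappa$ and $\beta\bmod12$. Hence it preserves $v$.

We claim that the Weil representation acts on $v$ by $\nu^t$. If $v(x)\ne0$, then $\operatorname{disc}x$ is $0$ modulo $t$ and $1$ modulo $24$. So $(x,x)/2\equiv t/24\pmod1$, and the generator $T$ of $\mathrm{Mp}_2(\mathbb Z)$ acts on $v$ by $e(t/24)$.

The generator $S$ acts by a multiple of the Fourier transform on $L'/L$. This group is the orthogonal sum of $\mathbb Z/12$ and, when $t=23$, the space of binary quadratic forms over $\mathbb F_{23}$. On the first summand, the primitive character $\chi_{12}$ is an eigenfunction of the Fourier transform.

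On the second summand, each $y$ with $\kappa(y)\ne0$ can be written in exactly $22$ ways as $y=u(y_2X-y_1Y)^2$. For such $y$ we have $e(-(x,y))=e\big(\bar6\,u\,x(y_1,y_2)/23\big)$, where $6\bar6\equiv1\pmod{23}$. Summing over $u$ gives a Gauss sum. So the Fourier transform of $\kappa$ is a constant multiple of
$$\sum_{y_1,y_2\in\mathbb F_{23}}\chi\big(x(y_1,y_2)\big)=23\cdot22\,\kappa(x).$$
This equality is clear for degenerate $x$. For nondegenerate $x$ the sum is zero, because $x$ takes all nonzero values equally often.

Thus $v$ spans a one-dimensional subrepresentation. A character of $\mathrm{Mp}_2(\mathbb Z)$ is determined by its value at $T$, so the claim follows.

Apply Theorem B to $\mathbf G=G\cdot v$. Take $z=[0,0,t]$ and $Z_\tau=[-6,12\tau,-6\tau^2]$, so that $(x,Z_\tau)=x(\tau,1)/t$. The poles of $\Psi$ lie at roots of forms of discriminant $-st=-23$, hence in $Z$. By (3) of Theorem B, $\Psi$ is holomorphic at every cusp, and its expansion at $\infty$ is
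$$\sum_{d,\beta\ge1}d^{\lambda-1}\chi_{12}(\beta)\,c(\beta^2/t)\,q^{d\beta/t}\sum_{\gamma\bmod t}\kappa([0,\beta,\gamma])\,e(d\gamma/t).$$
The inner sum vanishes unless $t\mid\beta$. In that case it is $(\frac dt)$ times a nonzero constant. So $\Psi$ is a nonzero multiple of $\mathcal S_t(G)$. ∎

### 2.2. A form of weight 4

Define
$$f=\sum_{n\ge1}b(n)q^n=q+\cdots,\qquad b(n)=\sum_{d\mid n}\chi(d)\,d\,(n/d)^3A(n/d).$$
The next lemma is an instance of Zagier duality between weights $-1/2$ and $5/2$.

**Lemma 4.** *Let $h=E_4^2E_6/\eta^{23}=q^{-23/24}+\sum_{n>0}c_h(n)q^{n/24}\in M^!_{5/2}(1,\nu)$. Then $f=-\mathcal S_1(h)$.*

*Proof.* For a prime $Q\ge5$, put $\mathcal T_Q=\chi_{12}(Q)T_{Q^2}$. This operator preserves $M^!_{-1/2}(1,\nu^{-1})$. It replaces the coefficients $c(n)$ by
$$\chi_{12}(Q)c(Q^2n)+\Big(\frac{-n}Q\Big)Q^{-2}c(n)+\chi_{12}(Q)Q^{-3}c(n/Q^2);$$
see [AAD, §3.3] or [Ro, §3].

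For $G=\sum c(n)q^{n/24}$ in this space, $t\in\{-1,23\}$ and $(n,6)=1$, put
$$\beta_t(G;n)=\sum_{d\mid n}\Big(\frac{-t}d\Big)d^{-2}\chi_{12}(n/d)\,c(tn^2/d^2).$$
Substitution gives $\beta_t(\mathcal T_QG;n)=\beta_t(G;Qn)+Q^{-3}\beta_t(G;n/Q)$. Define $\mathcal T_m$ for $(m,6)=1$ multiplicatively, with $\mathcal T_{Q^{i+1}}=\mathcal T_Q\mathcal T_{Q^i}-Q^{-3}\mathcal T_{Q^{i-1}}$. As in integral weight, it follows that
$$\beta_t(\mathcal T_mG;n)=\sum_{d\mid(m,n)}d^{-3}\beta_t(G;mn/d^2). \tag{2}$$

Let $F_m=m^3\mathcal T_mF$. By (2) with $t=23$ and $n=1$, the coefficient of $q^{23/24}$ in $F_m$ is $b(m)$.

All negative exponents of $F_m$ have the form $-d^2/24$. Since $\beta_{-1}(F;n)=n^{-2}$, equation (2) gives $\beta_{-1}(F_m;n)=mn^{-2}\sum_{d\mid(m,n)}d$. By Möbius inversion, the principal part of $F_m$ is
$$\sum_{d\mid m}\chi_{12}(d)\frac md\,q^{-d^2/24}.$$

The product $F_mh$ is weakly holomorphic of weight $2$ and level $1$, so its constant term vanishes:
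$$b(m)+\sum_{d\mid m}\frac md\,\chi_{12}(d)\,c_h(d^2)=0 .$$
Hence $f$ and $-\mathcal S_1(h)$ agree at exponents coprime to $6$. In both series, multiplying the exponent by $2$ or $3$ multiplies the coefficient by $2$ or $3$, respectively. So the series are equal. ∎

## 3. Proof of Theorem 2

Fix a split prime $\ell$, so $\ell\ge13$. Write $\Theta=q\,\frac d{dq}$ and $\big(\sum c(n)q^n\big)|U=\sum c(\ell n)q^n$.

### 3.1. Local filtrations

Let $X$ be the modular curve $X_1(6)$ over $\overline{\mathbb F}_\ell$. Recall that $\Gamma_0(6)=\pm\Gamma_1(6)$. The curve $X$ has genus $0$ and four cusps, so the Hodge bundle $\omega$ has degree $1$. Fix a prime $\mathfrak l$ of $\overline{\mathbb Q}$ above $\ell$. We use the following standard facts [Ka1, Ka2].

- A holomorphic form of weight $k$ on $\Gamma_0(6)$ with $\mathfrak l$-integral expansion reduces to a section of $\omega^k$. A rational section of $\omega^k$ is determined by its expansion at $\infty$.
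- The Hasse invariant $H=\overline{E}_{\ell-1}$ has expansion $1$. It has $\ell-1$ simple zeros, the supersingular points. The form $B=\overline E_{\ell+1}$ vanishes at none of them.
- If $\varphi$ is a rational section of $\omega^k$, then $\Theta\varphi$ is the expansion of the section $H\partial\varphi+\frac k{12}B\varphi$ of $\omega^{k+\ell+1}$. Here $\partial$ is Serre's derivative, which is regular wherever $\varphi$ is. If $\varphi$ is regular at a cusp, then $\Theta\varphi$ vanishes there.

The last fact passes from holomorphic to rational sections by the quotient rule.

For a supersingular point $x$ and a rational section $\varphi$ of $\omega^k$, put
$$w_x(\varphi)=k-(\ell-1)\operatorname{ord}_x\varphi,$$
with $w_x(0)=-\infty$. This is unchanged when $\varphi$ is multiplied by $H$. So it depends only on the expansion of $\varphi$ and on $k$ modulo $\ell-1$. Divide $\varphi\neq0$ by $H^{\operatorname{ord}_x\varphi}$ and evaluate the formula for $\Theta$ at $x$. This gives
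$$w_x(\Theta\varphi)\le w_x(\varphi)+\ell+1,\quad\text{with equality if }\ell\nmid w_x(\varphi). \tag{3}$$

For $j\ge0$, define
$$g_j=\sum_{n\ge1}\gamma_j(n)q^n\in\mathbb F_\ell[[q]],\qquad \gamma_j(n)=\sum_{d\mid n}\chi(d)\,d^{\ell-3}A(\ell^jn/d).$$
In this section we also write $f$ for its reduction modulo $\ell$. Directly from the definitions,
$$g_{j+1}=g_j|U,\qquad \Theta^3g_0=f,\qquad \gamma_j(2n)=2^{-2}\gamma_j(n),\qquad\gamma_j(3n)=3^{-2}\gamma_j(n). \tag{4}$$

**Lemma 5.**

1. *The series $f$ and $g_0$ are expansions of rational sections of $\omega^4$ and $\omega^{2\ell-4}$, respectively. Both are regular at all supersingular points.*
2. *For $j\ge1$, the series $g_j$ is the reduction of a cusp form of weight $\ell-3$ on $\Gamma_0(6)$.*

*Proof.* (1) We have $f=-\mathcal S_1(h)$ and $g_0\equiv\mathcal S_{23}(E_{\ell-1}F)$. Proposition 3 applies, with $\lambda=2$ and $\lambda=\ell-2$ respectively.

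Let $\mathcal H$ be the Hilbert class polynomial of discriminant $-23$. Put $W_0=\Delta^3\mathcal H(j(\tau))$. This is a holomorphic form with integer coefficients that vanishes on $Z$. Multiplying either lift by $W_0^\lambda$ gives a holomorphic form with $\ell$-integral coefficients.

Since $\ell$ is split, Deuring's theorem says that the roots of $\mathcal H$ reduce to ordinary invariants. So the reduction of $W_0$ vanishes at no supersingular point. This proves (1).

(2) Apply Theorem A to the form $F^{(\ell)}$ in (1), with $t=23\ell$ and $\lambda=(\ell-3)/2$. Since $(\frac d\ell)d^{(\ell-5)/2}\equiv d^{\ell-3}$, we obtain $g_1\equiv\chi_{12}(\ell)\,\mathcal S_{23\ell}(F^{(\ell)})$. This proves the case $j=1$. The other cases follow because $U\equiv T_\ell\pmod\ell$. ∎

### 3.2. The first step

**Lemma 6.** $g_1\ne0$.

*Proof.* If $\ell=13$, then $\gamma_1(1)=p(162)=129913904637\equiv10\pmod{13}$.

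Now let $\ell\ge29$. The space $M_{12}(\Gamma_0(6))$ has dimension $13$, and $Z$ consists of $12$ algebraic points. So some nonzero $W$ in this space, with coefficients in a number field, vanishes on $Z$. Scale $W$ to be $\mathfrak l$-integral with nonzero reduction.

By Proposition 3 and Lemma 4, $W^2f$ is holomorphic. It reduces to a nonzero section of $\omega^{28}$ that vanishes at $\infty$, and so has at most $27$ other zeros. There are $\ell-1\ge28$ supersingular points. Hence $f(x)\ne0$ at some supersingular $x$, that is, $w_x(f)=4$.

None of $4,5,\dots,\ell-1$ is divisible by $\ell$. So (3) gives
$$w_x(\Theta^{\ell-4}f)=4+(\ell-4)(\ell+1)=\ell^2-3\ell .$$
If $g_1=g_0|U$ were zero, then $g_0=\Theta^{\ell-1}g_0=\Theta^{\ell-4}f$ by (4). But Lemma 5 gives $w_x(g_0)\le2\ell-4<\ell^2-3\ell$. This is a contradiction. ∎

### 3.3. The inductive step

**Lemma 7.** *If $j\ge1$ and $g_j\ne0$, then $g_{j+1}\ne0$.*

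*Proof.* Put $g=g_j$ and suppose that $g|U=0$. Then $\Theta^{\ell-1}g=g$, and in particular $\Theta^4g\ne0$. We first show that $\Theta^4g$ is a cusp form of weight $6$.

Fix a supersingular point $x$ and put $w_i=w_x(\Theta^ig)$. Then $w_{\ell-1}=w_0\le\ell-3$. The series $\Theta^4g$ comes from a holomorphic section of weight $5\ell+1=6+5(\ell-1)$. So $w_4=6+s(\ell-1)$ for an integer $s\le5$.

Suppose that $s\ge1$. Then $w_4\equiv6-s\pmod\ell$, and none of $6-s,\,7-s,\dots,\ell-s$ is divisible by $\ell$. By (3),
$$w_{\ell-1}=w_4+(\ell-5)(\ell+1)>\ell-3,$$
which is false. Hence $s\le0$ at every $x$. So the section is divisible by $H^5$, and $\Theta^4g$ comes from a section of $\omega^6$ that vanishes at the four cusps.

Such sections form a space of dimension $3$. It contains the reductions of
$$\begin{aligned}
u_1&=\eta(\tau)^6\eta(3\tau)^6=q-6q^2+9q^3+4q^4+\cdots,\\
u_2&=u_1(2\tau)=q^2-6q^4+\cdots,\\
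u_3&=\big(\eta(\tau)\eta(2\tau)\eta(3\tau)\eta(6\tau)\big)^2\big(2E_2(2\tau)-E_2(\tau)\big)=q+22q^2-27q^3-20q^4+\cdots.
\end{aligned}$$
The matrix of their first three coefficients has determinant $-36$. So they form a basis, and an element $\sum c_nq^n$ of the space is determined by $c_1,c_2,c_3$. Each $u_i$ satisfies the relation
$$c_4=4c_1-6c_2-4c_3,$$
and therefore so does every element.

By (4), the coefficients of $\Theta^4g$ satisfy $c_2=4c_1$, $c_3=9c_1$ and $c_4=16c_1$. The relation gives $72c_1=0$. Hence $c_1=c_2=c_3=0$ and $\Theta^4g=0$, a contradiction. ∎

*Proof of Theorem 2.* By Lemmas 5–7, $g_j$ is a nonzero holomorphic section of $\omega^{\ell-3}$. It has only $\ell-3$ zeros, so $w_x(g_j)=\ell-3$ for some supersingular $x$. By (3), $\Theta g_j\ne0$. Thus $\gamma_j(n)\ne0$ for some $n$ coprime to $\ell$. It follows that $A(\ell^jm)\not\equiv0\pmod\ell$ for some $m\mid n$, and this $m$ is coprime to $6\ell$. ∎

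## 4. Hecke algebras and Galois groups

Fix any prime $\ell\ge5$ and an integer $e\ge1$. The first lemma is a version of a construction in [AO, Tr] that keeps track of the multiplier.

**Lemma 8.** *There are an integer $\lambda\ge2$ with $\lambda\equiv-1\pmod{(\ell-1)\ell^{e-1}}$ and a form $\Phi_\ell\in S_{\lambda+1/2}(\ell^2,\nu^{-1})$ with integer coefficients such that*
$$\Phi_\ell\equiv F^\flat:=\sum_{(\frac{-n}\ell)\ne1}a(n)q^{n/24}\pmod{\ell^e}.$$

*Proof.* The function $\varphi=\eta(\ell^2\tau)/\eta(\tau)=\sum c(n)q^n$ is modular of weight $0$ on $\Gamma_0(\ell^2)$. It has no zeros or poles in the upper half-plane. The series
$$\varphi^\flat=\sum_{(\frac{-24n}\ell)\ne1}c(n)q^n=\frac12\Big(\varphi+\varphi|U_\ell V_\ell-\Big(\frac{-24}\ell\Big)\varphi\otimes\Big(\frac\cdot\ell\Big)\Big)$$
is weakly holomorphic of weight $0$ on the same group.

All exponents of $\eta(\ell^2\tau)$ lie in $\frac\ell{24}\mathbb Z$. Therefore $F^\flat=\varphi^\flat/\eta(\ell^2\tau)=(\varphi^\flat/\varphi)F$, which lies in $M^!_{-1/2}(\ell^2,\nu^{-1})$. It vanishes at $\infty$, because the term $n=-1$ has been removed.

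The form $E=\eta(\tau)^{\ell^2}/\eta(\ell^2\tau)$ has weight $(\ell^2-1)/2$ and trivial character on $\Gamma_0(\ell^2)$. It is congruent to $1$ modulo $\ell$, and it vanishes at every cusp other than $\infty$. Take $\Phi_\ell=F^\flat E^{\ell^s}$ with $s$ large. ∎

By Theorem A,
$$\Psi_\ell:=\mathcal S_{23}(\Phi_\ell)\in S_{2\lambda}(\Gamma_0(6\ell^2))\cap\mathbb Z[[q]].$$
Let $\mathbb T$ be the ring of endomorphisms of this lattice generated by the $T_Q$ for primes $Q\nmid6\ell$. Put $R_\ell=\mathbb T/\ell^e\mathbb T$, a finite commutative ring. For $(m,6\ell)=1$, define
$$P_m=\sum_{d\mid m}\mu(d)\chi(d)d^{-2}T_{m/d}\in R_\ell .$$
Then $P_m$ is multiplicative in $m$. Since $Q^{2\lambda-1}\equiv Q^{-3}\pmod{\ell^e}$, we have
$$P_1=1,\qquad P_Q=T_Q-\chi(Q)Q^{-2},\qquad P_{Q^{i+1}}=T_QP_{Q^i}-Q^{-3}P_{Q^{i-1}}\quad(i\ge1). \tag{5}$$

Let $j\ge0$, and assume $j\ge1$ if $\ell$ is split. Let $(m,6\ell)=1$. The coefficient of $q^{\ell^j}$ in $T_m\Psi_\ell$ is the coefficient of $q^{\ell^jm}$ in $\Psi_\ell$. Modulo $\ell^e$, this is $\sum_{d\mid m}\chi(d)d^{-2}A(\ell^jm/d)$. Möbius inversion gives
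$$A(\ell^jm)\equiv[q^{\ell^j}]\,P_m\Psi_\ell\pmod{\ell^e}. \tag{6}$$

**Lemma 9.** *There is a finite Galois extension $K_\ell/\mathbb Q$ containing the $\ell^e$-th roots of unity, unramified outside $6\ell$, whose inertia groups at $2$ and $3$ are $\ell$-groups. It has the following properties for primes $Q,Q'\nmid6\ell$.*

1. *If $\operatorname{Frob}_Q=1$, then $Q=1$ and $T_Q=2$ in $R_\ell$.*
2. *If $\operatorname{Frob}_Q$ is a complex conjugation, then $Q=-1$ and $T_Q=0$ in $R_\ell$.*
3. *If $\operatorname{Frob}_{Q'}$ is conjugate to $\operatorname{Frob}_Q^n$ with $n\ge1$, then $Q'=Q^n$ in $R_\ell$, and*
$$T_{Q'}=\xi^n+(Q^{-3}\xi^{-1})^n\quad\text{in }R_\ell[\xi]/(\xi^2-T_Q\xi+Q^{-3}).$$
*In particular, $T_{Q'}=T_Q$ when $n=1$.*

*Proof.* The argument follows [Se] and [AAT, §2]. The systems of eigenvalues of $\mathbb T$ are those of the newforms of weight $2\lambda$, trivial character and level dividing $6\ell^2$. Let $\rho_1,\dots,\rho_k$ be their $\ell$-adic Galois representations, realized over the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_\ell$.

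Each $\rho_i$ is odd and unramified outside $6\ell$. The trace of $\rho_i(\operatorname{Frob}_Q)$ is the eigenvalue of $T_Q$, and its determinant is $Q^{2\lambda-1}$. The levels are divisible by neither $4$ nor $9$. Hence each $\rho_i$ is unipotent on inertia at $2$ and $3$; see [AAT, Theorem 2.1].

The eigenvalues embed $\mathbb T\otimes\mathbb Z_\ell$ in $\mathcal O^k$. So there is an $s$ such that the preimage of $\ell^s\mathcal O^k$ lies in $\ell^e(\mathbb T\otimes\mathbb Z_\ell)$. Let $K_\ell$ be the field cut out by $\bigoplus\rho_i\bmod\ell^s$ together with the cyclotomic character modulo $\ell^e$. Unipotent matrices over $\mathcal O/\ell^s$ have $\ell$-power order, so the assertions about ramification hold.

For a $2\times2$ matrix $C$ we have $\operatorname{tr}C^n=D_n(\operatorname{tr}C,\det C)$, where $D_n$ is the integral polynomial with $D_n(x+y,xy)=x^n+y^n$. In the three cases, consider respectively the elements
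$$T_Q-2,\qquad T_Q,\qquad T_{Q'}-D_n(T_Q,Q^{2\lambda-1}).$$
Each has all its eigenvalues in $\ell^s\mathcal O$, and so vanishes in $R_\ell$. The congruences for $Q$ and $Q'$ come from the cyclotomic character. ∎

## 5. Proof of Theorem 1

Replacing $M$ by $23M$, we may assume that $23\mid M$. For each $\ell^e\,\|\,M$, take $\Psi_\ell$, $R_\ell$ and $K_\ell$ as in §4. Note that $K_{23}\supset\mathbb Q(\sqrt{-23})$. Put $K_2=\mathbb Q(\sqrt3)$, the field of $\chi_{12}$. Let $K$ be the compositum of the $K_\ell$ for $\ell\mid2M$.

### Step 1. Independence

We claim that
$$\operatorname{Gal}(K/\mathbb Q)=\prod_{\ell\mid2M}\operatorname{Gal}(K_\ell/\mathbb Q). \tag{7}$$
For $\ell\mid M$, let $K'$ be the compositum of the $K_{\ell'}$ with $\ell'\mid 2M$ and $\ell'<\ell$. Then $K'$ is unramified at $\ell$, and its inertia groups at $2$ and $3$ have order prime to $\ell$. By Lemma 9, $K_\ell\cap K'$ is therefore unramified at every prime. By Minkowski's theorem it equals $\mathbb Q$. This proves (7) by induction.

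### Step 2. Separating the primes dividing $M$

The recursion (5) is invertible and $R_\ell$ is finite. So each sequence $(P_{Q^i})_{i\ge0}$ is purely periodic. Choose $J\ge1$ such that $P_{\ell'^J}=1$ in $R_\ell$ for all distinct primes $\ell,\ell'\mid M$.

Put $j_\ell=J$ if $\ell$ is split, and $j_\ell=0$ otherwise. Let $m_0=\prod_{\ell\mid M}\ell^{j_\ell}$. Define the additive map
$$\Lambda_\ell:R_\ell\to\mathbb Z/\ell^e,\qquad \Lambda_\ell(T)=[q^{\ell^{j_\ell}}]\,T\Psi_\ell .$$
By (6) and the choice of $J$,
$$A(m_0m)\equiv\Lambda_\ell(P_m)\pmod{\ell^e}\qquad\text{for all }\ell\mid M\text{ and }(m,6M)=1. \tag{8}$$

### Step 3. A unit value

*For each $\ell\mid M$ there is an $m$ coprime to $6M$ such that $\Lambda_\ell(P_m)$ is a unit.*

If $\ell$ is not split, then $\Lambda_\ell(P_1)=A(1)=1$.

If $\ell$ is split, then Theorem 2 and (6) show that $\Lambda_\ell$ is nonzero modulo $\ell$. The ring $R_\ell$ is spanned by products $T_{Q_1}\cdots T_{Q_k}$. By Chebotarev's theorem and Lemma 9(3), the $Q_i$ may be taken distinct and coprime to $6M$. Since $T_Q=P_Q+\chi(Q)Q^{-2}$, the $P_m$ with $(m,6M)=1$ span $R_\ell$. So one of them has unit image.

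### Step 4. All values

*For each $\ell\mid M$, the values $\Lambda_\ell(P_m)$ with $(m,6M)=1$ exhaust $\mathbb Z/\ell^e$.*

**The case $\ell\ne23$.** Take $m$ from Step 3. By (7) and Chebotarev's theorem, there is a prime $Q\nmid6Mm$ with $\chi(Q)=-1$ and trivial Frobenius in $K_\ell$. By (5) and Lemma 9(1), $P_{Q^i}=2i+1$. So
$$\Lambda_\ell(P_{mQ^i})=(2i+1)\Lambda_\ell(P_m),$$
and this takes every value.

**The case $\ell=23$.** Here $\chi(Q)$ cannot be chosen independently of the Frobenius in $K_{23}$. We use instead a prime $Q$ for which $T_Q$ acts by $-2$.

For $23\nmid d$ we have $d^9\equiv\chi(d)d^{-2}\pmod{23}$. Hence $\Psi_{23}\equiv\mathcal S_1(F^{(23)})\pmod{23}$. The form $F^{(23)}$ lies in the one-dimensional space $S_{21/2}(1,\nu)=\mathbb C\,\eta E_{10}$. By Theorem A, its lift is an eigenform of $T_7$ in weight $20$.

Since $2\lambda\equiv20\pmod{22}$, it follows that $\Psi_{23}$ is an eigenform of $T_7$ modulo $23$. Using $p(47)=124754$, we find that the eigenvalue is
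$$A(7)+\chi(7)7^{-2}=-p(47)-7^{-2}\equiv13\pmod{23}.$$
Also $7^{-3}\equiv11\pmod{23}$. The polynomial $X^2-13X+11$ has discriminant $10$ modulo $23$, and both $10$ and $11$ are nonresidues. So its roots $\alpha,\bar\alpha$ are conjugate in $\mathbb F_{23^2}$, and
$$\alpha^{24}=11,\qquad \alpha^{264}=\bar\alpha^{264}=11^{11}=-1 .$$

The finite ring $R_{23}[\xi]/(\xi^2-T_7\xi+7^{-3})$ contains $R_{23}$, and $\xi$ is a unit in it. Choose $n=264\cdot23^s$ with $s\ge e$ so large that $y=\xi^n$ has order prime to $23$. Choose a prime $Q\nmid6M$ whose Frobenius in $K_{23}$ is conjugate to $\operatorname{Frob}_7^n$.

By Lemma 9(3), $Q\equiv7^n\equiv1\pmod{23^e}$ and $T_Q=y+y^{-1}$. In particular $\chi(Q)=1$. Induction using (5) gives
$$P_{Q^i}=(-1)^i\sum_{k=-i}^i(-y)^k .$$
Let $L$ be twice the order of $y$. Then $(-y)^L=1$, so
$$P_{Q^{Lu}}=1+u\,(P_{Q^L}-1)\qquad(u\ge0). \tag{9}$$

Modulo $23$, the operator $T_Q=D_n(T_7,7^{-3})$ acts on $\Psi_{23}$ by $\alpha^n+\bar\alpha^n=-2$. By (5), $P_{Q^i}$ then acts by $(-1)^i(2i+1)$. Therefore
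$$\Lambda_{23}(P_{Q^L}-1)\equiv2L\not\equiv0\pmod{23}.$$
By (9), $\Lambda_{23}(P_{Q^{Lu}})$ takes every value modulo $23^e$.

### Step 5. Gluing

By Step 4, for each $\ell\mid M$ we can choose $m_\ell$ coprime to $6M$ with $\Lambda_\ell(P_{m_\ell})=\chi_{12}(m_0)\,r$.

For each $\ell\mid M$ and each prime $Q\mid m_\ell$, choose a prime $Q'\nmid6M$ whose Frobenius is:

- conjugate to $\operatorname{Frob}_Q$ in $K_\ell$;
- trivial in $K_2$;
- for every other $\ell'\mid M$, trivial in $K_{\ell'}$ if $\chi(Q)=1$, and a complex conjugation in $K_{\ell'}$ if $\chi(Q)=-1$.

By (7) and Chebotarev's theorem this is possible, with all the chosen primes distinct.

These conditions give $\chi_{12}(Q')=1$. They also give $\chi(Q')=\chi(Q)$, whether or not $\ell=23$. By Lemma 9(3) and (5), $P_{Q'^i}=P_{Q^i}$ in $R_\ell$ for all $i$.

In $R_{\ell'}$ with $\ell'\ne\ell$, the triple $(T_{Q'},Q',\chi(Q'))$ is either $(2,1,1)$ or $(0,-1,-1)$. In both cases (5) gives $P_{Q'^i}=1$ for all $i$.

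Replace every prime $Q$ in the factorization of $m_\ell$ by the corresponding $Q'$, keeping the exponents. Let $m_*$ be the product of the resulting integers over all $\ell\mid M$. Then $\chi_{12}(m_*)=1$, and $P_{m_*}=P_{m_\ell}$ in $R_\ell$ for every $\ell\mid M$.

Let $\mathcal U$ be the set of positive integers whose prime factors all split completely in $K$ and do not divide $6Mm_*$. For $u\in\mathcal U$ we have $\chi_{12}(u)=1$, and $P_u=1$ in every $R_\ell$. Put $m=m_0m_*u$. By (8) and the Chinese remainder theorem, $A(m)\equiv\chi_{12}(m_0)\,r\pmod M$. Since $\chi_{12}(m)=\chi_{12}(m_0)$, this says that
$$p\Big(\frac{23m^2+1}{24}\Big)\equiv r\pmod M\qquad\text{for every }u\in\mathcal U .$$

Finally, the primes allowed in $\mathcal U$ form a Frobenian set of density $\delta=1/[K:\mathbb Q]$. By [Se, §2], the number of $u\in\mathcal U$ with $u\le Y$ is $\gg Y/(\log Y)^{1-\delta}$. Taking $Y=\sqrt X/(m_0m_*)$ completes the proof. ∎
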